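\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{mainthm}[thm]{Main Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Reconstruction of flows by differential equations]{Reconstruction of flows on finite-dimensional compact metric spaces by ordinary differential equations with unique solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Reconstruction theorem, global attractor, inertial form, Osgood condition, topological dimension, trajectory-separation property, Navier--Stokes equations}
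\subjclass[2020]{Primary 37L30; Secondary 37B02, 34A12, 54F45}

\maketitle
{\bf Abstract.} Many dissipative partial differential equations have a finite-dimensional global attractor. A problem going back to the 1990s asks whether the dynamics on such an attractor is that of a finite system of ordinary differential equations with unique solutions. The known affirmative answers need an inertial manifold or strong metric hypotheses on the attractor.

We show that finite topological dimension suffices. For any flow on a $d$-dimensional compact metric space and any $N\geq 163(d+1)$, a generic $\R^N$-valued observable which is $C^1$ along orbits embeds the flow in the flow of a vector field on $\R^N$ satisfying Osgood's uniqueness condition. Nothing is assumed about equilibria, periodic orbits or entropy. The theorem applies in particular to the attractor of the two-dimensional Navier--Stokes equations. A covering lemma in its proof uses a version for flows of Kato's trajectory-separation property.

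\section{Introduction}

In what follows, spaces are separable and metrizable and $\dim$ is the covering dimension. A {\it flow} on $X$ is a continuous action $\varphi=(\varphi_t)_{t\in\R}$ of the real line. We say that an equation $\dot z=V(z)$ in $\R^N$ {\it reconstructs} $(X,\varphi)$ through an embedding $F:X\to\R^N$ if $V$ is continuous, every initial value problem has exactly one solution, and $t\mapsto F(\varphi_tx)$ is a solution for each $x\in X$.

Takens \cite{Tak81} showed that the state of a generic smooth system can be recovered from finitely many values of a generic observable. Kato proved a purely topological theorem of this kind for a class of spaces that includes PL-manifolds and Menger manifolds.

\begin{thm}{\rm (Kato \cite{Kat20})}
Let $X$ be a $d$-dimensional compact metric space in the class $0$-$\mathcal{DCR}$ of \cite{Kat20}. For a generic pair of maps $T:X\to X$ and $f:X\to\R$, the vector $(fT^j(x))_{j=0}^{2d}$ determines $T^{2d}(x)$.
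\end{thm}

In continuous time one would like to recover an equation of motion as well as the state. This question has been studied mainly for dissipative partial differential equations. It was discussed by Eden, Foias, Nicolaenko and Temam \cite{EFNT94}, and then by Robinson \cite{Rob99} and Romanov \cite{Rom00}; see also \cite{PRS11,Rob11}.

\begin{prob}\label{problem}
Let $\cA$ be a finite-dimensional global attractor on which the dynamics is invertible. Is this dynamics reconstructed, through some embedding $\cA\to\R^N$, by an ordinary differential equation with unique solutions?
\end{prob}

The difficulty is uniqueness. If $\cA$ has finite box dimension, then generic linear maps embed it in $\R^N$ with a H\"older inverse \cite{Man81,HK99}. The resulting vector field is only known to be H\"older, which does not exclude other solutions. The answer is affirmative when there is an inertial manifold, and the analogous question for homeomorphisms is treated in \cite{Rob99,RS16}. The result closest to ours is the following.

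\begin{thm}\label{prs}{\rm (Pinto de Moura, Robinson and S\'anchez-Gabites \cite{PRS11})}
Let $\cA$ be the global attractor of an equation $\dot u=\mathcal G(u)$ in a real Hilbert space. Suppose that $\cA-\cA$ has finite Assouad dimension and that $\mathcal G$ is Lipschitz on $\cA$. Then for every $\epsilon>0$ the dynamics on $\cA$ is reconstructed, through a linear embedding $L$, by an equation whose global attractor lies in the $\epsilon$-neighborhood of $L\cA$.
\end{thm}

These hypotheses are not known to hold for the two-dimensional Navier--Stokes equations. Moreover, Eden, Kalantarov and Zelik \cite{EKZ13} constructed parabolic equations whose attractors have finite box dimension but lie in no finite-dimensional log-Lipschitz manifold. As far as we know, Problem \ref{problem} has remained open.

We answer it affirmatively. Our main results are Theorem \ref{main}, on arbitrary flows on finite-dimensional compact metric spaces, and Theorem \ref{attractor}, which removes both hypotheses from Theorem \ref{prs}. Our embeddings are nonlinear, but they can be taken arbitrarily close to a prescribed linear projection.

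As in \cite{Kat20}, we intersect countably many dense open sets of approximate reconstructions, and one step toward density uses boundaries which each orbit can meet at most $d$ times (Definition \ref{tsp}). Here these boundaries give a bound, depending only on $d$, for the number of long flow boxes in use at one time. The new step is to let each box announce itself one unit of time before it is used, by a signal growing at exponential rate $\lambda$ from the size $e^{-\lambda}$. The velocity then becomes a $C\lambda$-Lipschitz function of the position up to an error of about $e^{-\lambda}$, where $C$ depends only on $d$. Such an estimate for infinitely many $\lambda$ implies Osgood's condition.

General position along orbits goes back to Kulesza \cite{Kul95} and Lindenstrauss \cite{Lin95}, and Gutman \cite{Gut15} used it to construct markers. Proposition \ref{boxes} is a form of the long and thin covers of Bartels, L\"uck and Reich \cite{BLR08} and Kasprowski and R\"uping \cite{KR17}; we prove the version we need. Extending a vector field with its modulus of continuity in order to obtain uniqueness is also the method of \cite{PRS11}.

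\section{Definitions and notations}

Until the end of Section 6, $\varphi$ is a flow on a compact metric space $X$ with $\dim X\leq d$. For $I\subset\R$ and $A\subset X$, let $\varphi_IA=\{\varphi_tx: t\in I,\ x\in A\}$. Our reference for dimension theory is \cite{Eng95}.

Let $C^1_\varphi(X,\R^m)$ be the space of continuous maps $F:X\to\R^m$ for which
$$\dot F(x)=\frac{d}{dt}\Big|_{t=0}F(\varphi_tx)$$
exists everywhere and is continuous in $x$. It is a Banach space with the norm $\|F\|_1=\sup|F|+\sup|\dot F|$. Averaging over short orbit segments shows that it is uniformly dense in $C(X,\R^m)$. When two points $x,y\in X$ are under consideration, we write $\Delta F=F(x)-F(y)$.

An {\it Osgood modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with
$$\omega(0)=0,\qquad \omega(r)>0\ \ (r>0),\qquad \int_0^1\frac{dr}{\omega(r)}=\infty .$$
An {\it Osgood field} is a bounded map $V:\R^N\to\R^N$ such that $|V(z)-V(z')|\leq\omega(|z-z'|)$ for some Osgood modulus $\omega$. By the theorems of Peano and Osgood \cite{Har64}, the equation $\dot z=V(z)$ then has unique solutions, forward and backward, and generates a flow on $\R^N$.

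For $T>0$, let $P_T$ be the set of $x$ such that $\varphi_tx=x$ for some $t\in(0,T]$. A limit of points whose periods tend to $0$ is an equilibrium, so the invariant set $P_T$ is closed.

A set $S\subset X$ is a {\it $T$-section} if $(t,z)\mapsto\varphi_tz$ maps $(-T,T)\times S$ homeomorphically onto an open subset of $X$. Such a set is locally compact and $\sigma$-compact. A {\it section} means a $7$-section, and we put $P=P_{14}$.

We fix a smooth nondecreasing function $\kappa:\R\to[0,1]$ with $\kappa=0$ on $(-\infty,1/4]$ and $\kappa=1$ on $[1,\infty)$. We also fix a smooth function $\chi:\R\to(0,\infty)$ with $\chi(u)=u$ for $u\geq1/2$.

Kato's property \cite[Definition 2.1]{Kat20} asks for a separating closed set that is met at most $d$ times by each orbit segment of a given length. We use the following version.

\begin{defn}\label{tsp}
Let $H_1,\dots,H_r$ be compact sets, each contained in a section. Let $E_s$ be the set of points whose orbit meets $H_i$ for at least $s$ indices $i$. The family $(H_i)$ has the {\rm trajectory-separation property (TSP)} if
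$$\dim(E_s\cap S)\leq d-s$$
for every section $S$ and $0\leq s\leq d+1$.
\end{defn}

The sets $E_s$ are invariant and $\sigma$-compact. The empty family has the TSP. Taking $s=d+1$, we see that {\it no orbit meets more than $d$ members of a family with the TSP}.

\section{Trajectory-separation and long flow boxes}

The first lemma is the classical construction of local sections.

\begin{lem}\label{section}
Every $x\notin P_{2T}$ lies in $T$-sections of arbitrarily small diameter.
\end{lem}

\begin{proof}
Choose $r>0$ and a continuous function $f$ with $f(\varphi_rx)>f(x)$. Subtracting a constant from $\int_0^rf\circ\varphi_t\,dt$, we obtain $u\in C^1_\varphi(X,\R)$ with $u(x)=0$ and $\dot u(x)>0$. Take $\delta\in(0,2T)$ with $\dot u>0$ on $\varphi_{[-\delta,\delta]}x$. Every small open neighborhood $O$ of $x$ satisfies $\dot u>0$ on $\varphi_{[-\delta,\delta]}O$, and $O\cap\varphi_{[\delta,2T]}O=\emptyset$.

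Put $S=O\cap u^{-1}(0)$. Then $S\cap\varphi_{(0,2T]}S=\emptyset$, so the map $(-T,T)\times S\to X$ is injective. If $z\in S$ and $t>0$ is small, then $u$ changes sign along $\varphi_{[-t,t]}y$ for all $y$ near $z$. Such a segment meets $S$ near $z$. Hence the map is open.
\end{proof}

\begin{lem}\label{extend}
Let $(H_i)_{i\leq r}$ have the TSP. Let $S'$ be a section and $R\subset O\subset S'$, with $R$ compact and $O$ open in $S'$. Then there is an open set $V$ of $S'$ containing $R$, with compact closure contained in $O$, such that $(H_1,\dots,H_r,\mathrm{bd}_{S'}V)$ has the TSP.
\end{lem}

\begin{proof}
First, if $A\subset S'$ is $\sigma$-compact and $S$ is a section, then
\begin{equation}\label{holonomy}
\dim(S\cap\varphi_\R A)\leq\dim A .
\end{equation}
Indeed, $S\cap\varphi_\R A$ is the union of the $\sigma$-compact sets $S\cap\varphi_{(k-1,k+1)}A$, $k\in\mathbb Z$. Each of these maps continuously and injectively to $A$ along the orbits, so the countable sum theorem applies.

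Next, a space $A$ of dimension at most $e\geq0$ contains an $F_\sigma$-set $A'$ with $\dim A'\leq0$ and $\dim(A\setminus A')\leq e-1$. To see this, pass $e$ times to the union of the boundaries of a suitable countable base. Each step lowers the bound on the dimension by one and discards a set of dimension at most $0$.

Choose such a set $A_s'$ in $E_s\cap S'$ for $0\leq s\leq d$, with $e=d-s$. The union of the $A_s'$ has dimension at most $0$. By the separation theorem we can choose $V$ so that $H=\mathrm{bd}_{S'}V$ misses this union. Then $\dim(E_s\cap H)\leq d-s-1$. For the enlarged family, $E_s$ is replaced by $E_s\cup\varphi_\R(E_{s-1}\cap H)$ when $s\geq1$. The TSP follows from \eqref{holonomy}.
\end{proof}

Put $q=24(d+1)+1$.

\begin{prop}\label{boxes}
Let $Y\subset X\setminus P$ be compact and let $\mathcal U$ be an open cover of $X$. There are finitely many sections $S_\alpha$, compactly supported continuous functions $a_\alpha:S_\alpha\to[0,1]$ and colors $c(\alpha)\in\{1,\dots,q\}$ such that\\
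$(1)$ each $S_\alpha$ lies in a member of $\mathcal U$,\\
$(2)$ the sets $\varphi_{[-3,3]}(a_\alpha^{-1}(1))$ cover $Y$, and\\
$(3)$ the sets $\varphi_{[-6,6]}(\supp a_\alpha)$ of any one color are pairwise disjoint.
\end{prop}

\begin{proof}
By Lemma \ref{section}, choose sections $S_1,\dots,S_m$ satisfying (1) and compact sets $A_j\subset S_j$ with $Y\subset\bigcup_j\varphi_{(-1,1)}A_j$. Order the pairs $\alpha=(j,c)$, $1\leq j\leq m$, $1\leq c\leq q$, lexicographically. We construct open sets $V_\alpha$ of $S_j$, with compact closures $B_\alpha\subset S_j$, so that their boundaries have the TSP and\\
$(a)$ for $z\in B_\alpha$, the segment $\varphi_{[-1,1]}z$ meets at most $d$ of the sets $B_{\alpha'}$ with $\alpha'<\alpha$,\\
$(b)$ $B_{(i,c)}\cap\varphi_{[-12,12]}B_{(j,c)}=\emptyset$ for $i<j$.

Suppose that this has been done for the sections before $S_j$. By $(a)$, applied to the largest index that occurs, an orbit segment of length $1$ meets at most $d+1$ of the sets $B_\alpha$ already chosen. A segment of length $24$ therefore meets fewer than $q$ of them. So the open sets
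$$O_c=\{z\in S_j:\ \varphi_{[-12,12]}z\cap B_{(i,c)}=\emptyset\ \mbox{ for all } i<j\}\qquad(1\leq c\leq q)$$
cover $S_j$. Write $A_j=\bigcup_cA_{(j,c)}$ with $A_{(j,c)}\subset O_c$ compact.

Now treat the indices $\alpha=(j,c)$ in order. The set
$$R=A_\alpha\setminus\bigcup_{\alpha'<\alpha}\varphi_{(-2,2)}V_{\alpha'}$$
is compact. For $z\in R$, the segment $\varphi_{[-1,1]}z$ misses every earlier $V_{\alpha'}$, so it can meet $B_{\alpha'}$ only in its boundary. By the TSP, it meets at most $d$ earlier sets $B_{\alpha'}$. This last condition on $z$ is open, so it holds on a neighborhood $O\subset O_c$ of $R$. Lemma \ref{extend} gives $V_\alpha$, and $(a)$ and $(b)$ hold.

By construction, the sets $\varphi_{(-2,2)}V_\alpha$ cover $\bigcup_jA_j$. Hence the sets $\varphi_{[-3,3]}B_\alpha$ cover $Y$. By $(b)$, the compact sets $\varphi_{[-6,6]}B_{(j,c)}$ are pairwise disjoint for fixed $c$. For $\alpha=(j,c)$, put $S_\alpha=S_j$ and $c(\alpha)=c$, and take $a_\alpha$ equal to $1$ on $B_\alpha$ and supported in a sufficiently small neighborhood of it.
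\end{proof}

\section{Observables on the short periodic orbits}

There are no long flow boxes at points of $P$. On this set we construct an exact smooth model instead. Every orbit in $P$ has the form $\varphi_{[0,14]}x$, so the orbit relation on $P$ is closed. Thus the orbit space $P^*$ is compact and metrizable, and each orbit has a base of invariant neighborhoods in $P$.

\begin{lem}\label{orbitspace}
$\dim P^*\leq d$.
\end{lem}

\begin{proof}
The set of equilibria embeds in $P^*$. By Lemma \ref{section}, the rest of $P^*$ is covered by the images of countably many sets $S\cap P$, where $S$ is a $T$-section for some small $T$. The map $S\cap P\to P^*$ is open and has finite fibers. By Alexandroff's theorem \cite[Section 1.12]{Eng95}, an open surjection with countable fibers from a locally compact space preserves dimension. The countable sum theorem finishes the proof.
\end{proof}

\begin{lem}\label{phase}
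Let $G\in C^1_\varphi(X,\R^m)$ and $\epsilon>0$. Each orbit $\Gamma\subset P$ has an invariant open neighborhood $O$ in $P$ with a continuous invariant function $\nu:O\to\R$, a continuous map $\zeta$ from $O$ to the unit circle of $\C$, and a smooth map $w:\C\to\R^m$ such that, on $O$,
$$\dot\zeta=i\nu\zeta,\qquad |w\circ\zeta-G|<\epsilon,\qquad |(w\circ\zeta)^{\textstyle\cdot}-\dot G|<\epsilon .$$
\end{lem}

\begin{proof}
If $\Gamma$ is an equilibrium $x_0$, take $\nu=0$, $\zeta=1$ and $w\equiv G(x_0)$.

Otherwise let $x_0\in\Gamma$ have least period $p>0$, and put $k=\lceil14/p\rceil!$. If points of $P$ converge to a point of $\Gamma$, every limit of their least periods is $jp$ for an integer $j$ with $1\leq j\leq14/p$, and $j$ divides $k$. Hence each $x$ in a small invariant neighborhood $O$ of $\Gamma$ has exactly one period $h(x)$ in $[kp-p/4,\,kp+p/4]$. The function $h$ is invariant, and it is continuous because its graph is closed. Put $\nu=2\pi k/h$.

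Choose a continuous $u:X\to\C$ with $u(\varphi_tx_0)=e^{2\pi it/p}$, and define
$$\zeta_1(x)=\frac1{h(x)}\int_0^{h(x)}e^{-i\nu(x)t}u(\varphi_tx)\,dt .$$
The integrand has period $h(x)$, so $\zeta_1(\varphi_tx)=e^{i\nu(x)t}\zeta_1(x)$. Also $\zeta_1=u$ on $\Gamma$. After shrinking $O$ we may put $\zeta=\zeta_1/|\zeta_1|$. On $\Gamma$, the map $G$ is a $C^1$ function of $\zeta$. Let $w$ be a smooth approximation of this function. The two inequalities then hold on $\Gamma$, and by continuity on a smaller $O$.
\end{proof}

Put $n_0=5(d+1)$.

\begin{prop}\label{periodic}
Let $G\in C^1_\varphi(X,\R^m)$ and $\epsilon>0$. There are $\Theta\in C^1_\varphi(X,\R^{n_0})$ and smooth maps $W:\R^{n_0}\to\R^{n_0}$, $g_0:\R^{n_0}\to\R^m$ such that, on $P$,
$$\dot\Theta=W\circ\Theta,\qquad|g_0\circ\Theta-G|<\epsilon,\qquad|(g_0\circ\Theta)^{\textstyle\cdot}-\dot G|<\epsilon .$$
\end{prop}

\begin{proof}
We may assume that $P\neq\emptyset$. By Lemma \ref{orbitspace} and Ostrand's theorem \cite{Ost65}, the cover of $P^*$ given by Lemma \ref{phase} has a finite open refinement that splits into $d+1$ disjoint families. We obtain invariant continuous functions $\rho_1,\dots,\rho_r:P\to[0,1]$, divided into classes $J_0,\dots,J_d$, with three properties. The sets $\rho_j^{-1}(1)$ cover $P$, the supports within a class are disjoint, and data $\nu_j,\zeta_j,w_j$ as in Lemma \ref{phase} are defined near $\supp\rho_j$.

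For $0\leq e\leq d$, put
$$\rho^e=\sum_{j\in J_e}\rho_j,\qquad\zeta^e=\sum_{j\in J_e}\rho_j\zeta_j .$$
By Tietze's theorem on $P^*$, choose invariant continuous functions $\nu^e,\ell^e$ on $P$ with $\nu^e=\nu_j$ and $\ell^e=j$ on $\supp\rho_j$ for $j\in J_e$. Let $\Theta=(\rho^e,\zeta^e,\nu^e,\ell^e)_{e=0}^d$ on $P$. Then $\dot\zeta^e=i\nu^e\zeta^e$, and the other coordinates have derivative $0$. This defines a polynomial field $W$.

Choose a smooth $w:\C\times\R\to\R^m$ with $w(\cdot,j)=w_j$ for $1\leq j\leq r$, and put
$$g_0=\frac{\sum_e\kappa(\rho^e)\,w(\zeta^e/\rho^e,\ell^e)}{\chi\big(\sum_e\kappa(\rho^e)\big)},$$
regarded as a function on $\R^{n_0}$. Terms with $\rho^e\leq1/4$ are read as $0$, so $g_0$ is smooth. On $P$, the map $g_0\circ\Theta$ is a convex combination of the maps $w_j\circ\zeta_j$ with invariant weights. This gives the two inequalities.

Finally, extend $\Theta-\dot\Theta$ from $P$ to a continuous map $v$ on $X$. The map $\int_0^\infty e^{-t}v\circ\varphi_t\,dt$ belongs to $C^1_\varphi(X,\R^{n_0})$ and agrees with $\Theta$ on $P$.
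\end{proof}

\section{Observables with an approximate equation of motion}

We begin with an elementary estimate.

\begin{lem}\label{cone}
Let $h$ be a vector-valued map on a subset of a Euclidean ball $\{|v|\leq R\}$. Suppose that $h$ is bounded by $M$ and $M$-Lipschitz. For $a,a'\geq0$ and $v,v'$ in the domain of $h$,
$$|ah(v)-a'h(v')|\leq M(R+2)\,|a(1,v)-a'(1,v')| .$$
\end{lem}

\begin{proof}
The left side is at most $M|a-a'|+Ma'|v-v'|$, and $a'|v-v'|\leq|av-a'v'|+R|a-a'|$.
\end{proof}

Put $n=3q+n_0+1=77(d+1)+4$. In the next proposition, $D$ carries the data from which $G$ is computed, and $Z$ announces these data in advance. It is essential that $C$ does not depend on $G$ or $\epsilon$.

\begin{prop}\label{model}
There is a constant $C$, depending only on $d$, with the following property. For $G\in C^1_\varphi(X,\R^m)$ and $\epsilon>0$, there are a smooth map $Q:\R^n\to\R^m$ and a constant $K\geq1$ such that, for every $\lambda\geq1$, some $D,Z\in C^1_\varphi(X,\R^n)$ satisfy\\
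$(1)$ $\|Q\circ D-G\|_1\leq C\epsilon$,\\
$(2)$ $|D|,|\dot D|,|Z|\leq K$ and $|\dot Z|\leq K\lambda$,\\
and, for all $x,y\in X$,\\
$(3)$ $|\Delta(Q\circ D)^{\textstyle\cdot}|\leq K|\Delta D|+Ke^{-\lambda}$,\\
$(4)$ $|\Delta\dot D|\leq C|\Delta Z|+K|\Delta D|+Ke^{-\lambda}$,\\
$(5)$ $|\Delta\dot Z|\leq(C\lambda+K)|\Delta Z|+K\lambda|\Delta D|+Ke^{-\lambda}$.
\end{prop}

\begin{proof}
The letter $C$ denotes constants depending only on $d$, and $K$ denotes constants independent of $\lambda$, $x$ and $y$. Fix smooth even functions $\beta,\sigma,\gamma:\R\to[0,1]$ such that
$$\begin{array}{ll}
\beta=1\mbox{ on }[-3,3],&\beta=0\mbox{ outside }(-4,4),\\
\sigma=0\mbox{ on }[-4,4],&\sigma=1\mbox{ outside }(-5,5),\\
\gamma=1\mbox{ on }[-5,5],&\gamma=0\mbox{ outside }(-6,6).
\end{array}$$

{\it Construction of $Q$.} Take $\Theta,W,g_0$ from Proposition \ref{periodic}. The paths $t\mapsto G(\varphi_tz)$, $z\in X$, form a compact subset of $C^1([-4,4],\R^m)$. So there are smooth maps $w_1,\dots,w_M:\R\to\R^m$ such that the open sets
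$$U_j=\{z:\ |w_j(t)-G(\varphi_tz)|<\epsilon\mbox{ and }|w_j'(t)-\dot G(\varphi_tz)|<\epsilon\mbox{ for }|t|\leq4\}$$
cover $X$. Choose a smooth $g:\R^2\to\R^m$ with $g(t,j/M)=w_j(t)$, and put $g_c=g$ for $1\leq c\leq q$.

Write $\xi\in\R^n$ as $(\xi_0,\xi_1,\dots,\xi_q)$, with $\xi_0\in\R^{1+n_0}$ and $\xi_c\in\R^3$ for $c\geq1$. Let $\xi_c^0$ be the first coordinate of $\xi_c$. Let $\hat\xi_c$ be the vector of its other coordinates divided by $\max(\xi_c^0,1/4)$. Define
$$Q(\xi)=\frac{\sum_{c=0}^q\kappa(\xi_c^0)\,g_c(\hat\xi_c)}{\chi\big(\sum_{c=0}^q\kappa(\xi_c^0)\big)} .$$
This map is smooth, and its derivative with respect to $\xi_c$ vanishes where $\xi_c^0\leq1/4$.

{\it Construction of $D$ and $Z$.} Given $\lambda$, let $U$ be the set on which
\begin{equation}\label{U}
|\dot\Theta-W\circ\Theta|<e^{-\lambda},\qquad|g_0\circ\Theta-G|<\epsilon,\qquad|(g_0\circ\Theta)^{\textstyle\cdot}-\dot G|<\epsilon .
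\end{equation}
It is an open neighborhood of $P$. Apply Proposition \ref{boxes} to $Y=X\setminus U$ and the cover $\{U_j\}$. For each $\alpha$, choose $j$ with $S_\alpha\subset U_j$ and put $\ell_\alpha=j/M$.

Fix a color $c\geq1$. If $x=\varphi_tz$ with $|t|\leq6$, $z\in\supp a_\alpha$ and $c(\alpha)=c$, associate to $x$ the triple $(a,t,\ell)=(a_\alpha(z),t,\ell_\alpha)$. It is unique. To all other points associate $(0,0,0)$. Put
$$D_c=a\,\beta(t)\,(1,t,\ell),\qquad Z_c=a\,\gamma(t)e^{-\lambda\sigma(t)}(1,t,\ell).$$
These maps are sums of functions compactly supported in the open boxes $\varphi_{(-7,7)}S_\alpha$, so they belong to $C^1_\varphi(X,\R^3)$. Next put
$$\tau=6\sum_{c=1}^q\kappa(D_c^0),\qquad D_0=\beta(\tau)(1,\Theta),\qquad Z_0=\gamma(\tau)e^{-\lambda\sigma(\tau)}(1,\Theta).$$
We have $|\dot D_c^0|\leq C$ for $c\geq1$, and hence $|\dot\tau|\leq C$. Assertion (2) follows. By Proposition \ref{boxes}(2), $\tau\geq6$ outside $U$. Thus \eqref{U} holds wherever $D_0\neq0$ or $Z_0\neq0$.

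{\it Proof of $(1)$.} If $\tau\leq3$, then $\kappa(D_0^0)=1$. Therefore $\sum_{c=0}^q\kappa(D_c^0)\geq1/2$ everywhere, and
$$Q\circ D-G=\sum_{c=0}^qp_c\,\big(g_c(\hat D_c)-G\big),\qquad p_c=\frac{\kappa(D_c^0)}{\sum_{c'}\kappa(D_{c'}^0)},\qquad|\dot p_c|\leq C .$$
Where $p_c>0$, we have $\hat D_c=(t,\ell)$ with $|t|<4$ if $c\geq1$, and $\hat D_0=\Theta$ if $c=0$. At such points $g_c(\hat D_c)-G$ and its derivative along the flow have norm less than $\epsilon$. This proves (1).

{\it Proof of $(3)$.} Let $b$ be a smooth compactly supported function equal to $\beta'/\beta$ on $\{\beta\geq1/4\}$. For $c\geq1$, define
$$\Phi_c(\xi)=b(\hat\xi_c^{\,1})\,\xi_c+\xi_c^0\,(0,1,0),$$
where $\hat\xi_c^{\,1}$ is the first coordinate of $\hat\xi_c$. Then $\dot D_c=\Phi_c(D)$ wherever $D_c^0\geq1/4$. Since $\kappa'$ vanishes on $(-\infty,1/4]$, it follows that
$$\dot\tau=6\sum_{c=1}^q\kappa'(D_c^0)\,\Phi_c^0(D)$$
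on all of $X$. So $\tau$ and $\dot\tau$ are locally Lipschitz functions of $D$, given by formulas that do not involve $\lambda$. In particular,
\begin{equation}\label{tau}
|\Delta\tau|+|\Delta\dot\tau|\leq K|\Delta D| .
\end{equation}
Wherever $D_0^0\geq1/4$, the vector $\dot D_0$ is within $e^{-\lambda}$ of
$$b(\tau)\,\dot\tau\,D_0+D_0^0\,\big(0,W(\hat D_0)\big).$$
This expression is again a fixed locally Lipschitz function $\Phi_0(D)$. Put $\Phi=(\Phi_0,\dots,\Phi_q)$. Since the derivative of $Q$ with respect to $\xi_c$ vanishes where $\xi_c^0\leq1/4$, we obtain
$$|(Q\circ D)^{\textstyle\cdot}-dQ(D)\,\Phi(D)|\leq Ke^{-\lambda}$$
on $X$. The map $\xi\mapsto dQ(\xi)\Phi(\xi)$ is Lipschitz on bounded sets, and (3) follows.

{\it Proof of $(4)$ and $(5)$.} Let $c\geq1$. Note that $Z_c=Z_c^0\,(1,t,\ell)$, that $Z_c^0=a$ for $|t|\leq4$, and that $\sigma=1$ wherever $\gamma'\neq0$. Hence
\begin{align*}
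\dot D_c&=Z_c^0\,\big[\beta'(t)(1,t,\ell)+\beta(t)(0,1,0)\big],\\
\dot Z_c&=Z_c^0\,\big[-\lambda\sigma'(t)(1,t,\ell)+(0,1,0)\big]+a\gamma'(t)e^{-\lambda}(1,t,\ell).
\end{align*}
As $(t,\ell)$ lies in $[-6,6]\times[0,1]$, Lemma \ref{cone} gives
$$|\Delta\dot D_c|\leq C|\Delta Z_c|,\qquad|\Delta\dot Z_c|\leq C\lambda|\Delta Z_c|+Ce^{-\lambda}.$$
For $c=0$, the same observations and \eqref{U} give, up to errors of norm at most $Ke^{-\lambda}$,
\begin{align*}
\dot D_0&\approx\beta'(\tau)\dot\tau\,Z_0+D_0^0\,(0,W\circ\Theta),\\
\dot Z_0&\approx-\lambda\sigma'(\tau)\dot\tau\,Z_0+Z_0^0\,(0,W\circ\Theta).
\end{align*}
The functions $\beta'(\tau)\dot\tau$ and $\sigma'(\tau)\dot\tau$ are bounded by $C$. By \eqref{tau}, their increments are at most $K|\Delta D|$. By Lemma \ref{cone}, the increments of the two terms involving $W$ are at most $K|\Delta D_0|$ and $K|\Delta Z_0|$, respectively. Adding these estimates over all $c$, we obtain (4) and (5).
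\end{proof}

\section{Reconstruction theorem for flows}

To combine $D$ and $Z$ in one observable, we place $Z$ in the normal directions of an embedded ball.

\begin{lem}\label{normal}
Let $B\subset\R^n$ be a closed ball and $\Psi:B\to\R^N$ a smooth embedding, where $N\geq2n$. There are a smooth family of linear isometries $A(\xi):\R^n\to\R^N$ $(\xi\in B)$ and constants $k,r>0$ such that
$$k|\xi-\xi'|+|v-v'|\leq2\,\big|\Psi(\xi)+A(\xi)v-\Psi(\xi')-A(\xi')v'\big|$$
for $\xi,\xi'\in B$ and $|v|,|v'|\leq r$.
\end{lem}

\begin{proof}
The normal bundle over $B$ is trivial, so we can choose $A(\xi)$ with range orthogonal to that of $d\Psi(\xi)$. Choose $k>0$ with $|\Psi(\xi)-\Psi(\xi')|\geq k|\xi-\xi'|$ on $B$. Then also $|d\Psi(\xi)h|\geq k|h|$.

Put $h=\xi-\xi'$, and let $e$ be the vector on the right side of the asserted inequality. For a constant $M$,
$$|e-d\Psi(\xi)h-A(\xi)(v-v')|\leq M|h|(|h|+r).$$
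Choose $r_1>0$ with $2Mr_1\leq k/5$, and put $r=\min(r_1,kr_1/6)$. If $|h|\leq r_1$, orthogonality gives
$$|e|\geq\frac{k|h|+|v-v'|}{\sqrt2}-\frac{k|h|}5\geq\frac{k|h|+|v-v'|}2 .$$
If $|h|>r_1$, then $|e|\geq k|h|-2r\geq(k|h|+2r)/2$, and $|v-v'|\leq2r$.
\end{proof}

For $C_*>0$ and an integer $j\geq1$, let $E(j;C_*)$ be the set of all $F\in C^1_\varphi(X,\R^N)$ such that\\
$(i)$ $F(x)\neq F(y)$ whenever $\dist(x,y)\geq1/j$, and\\
$(ii)$ for some $\mu\geq j$, we have $|\Delta\dot F|<C_*\mu|\Delta F|+e^{-\mu}$ for all $x,y\in X$.

\begin{mainthm}\label{main}{\rm (Reconstruction theorem for flows)}
Let $\varphi$ be a flow on a compact metric space $X$ with $\dim X\leq d$, and let $N\geq163(d+1)$. Then the following hold.\vspace{1mm}\\
$(1)$ {\rm (Approximate reconstruction)} There is $C_*>0$, depending only on $d$, such that every $E(j;C_*)$ is open and dense in $C^1_\varphi(X,\R^N)$.\vspace{1mm}\\
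$(2)$ {\rm (Osgood embedding)} There is a dense $G_\delta$-set $E$ of $C^1_\varphi(X,\R^N)$ such that each $F\in E$ is an embedding and satisfies $|\Delta\dot F|\leq\omega(|\Delta F|)$ for some Osgood modulus $\omega$.\vspace{1mm}\\
$(3)$ {\rm (Equation of motion)} For each $F\in E$ there is an Osgood field $V$ on $\R^N$ such that $\dot z=V(z)$ reconstructs $(X,\varphi)$ through $F$.
\end{mainthm}

\begin{proof}
We prove (1). Both $(i)$ and $(ii)$ are open conditions, by compactness of $X\times X$. For density, fix $F_0\in C^1_\varphi(X,\R^N)$ and $j$. Choose $H\in C^1_\varphi(X,\R^{m'})$, for some $m'$, with $|\Delta H|\geq1$ whenever $\dist(x,y)\geq1/j$. A uniform approximation of a large multiple of the distances to a fine finite net will do.

Let $\epsilon\in(0,1)$ satisfy $2C\epsilon<1$, where $C$ is the constant of Proposition \ref{model}. Apply that proposition to $G=(F_0,H)$. Denote the resulting map by $Q=(Q_1,Q_2)$ and the resulting constant by $K_0$. Put
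$$\theta=\epsilon/K_0,\qquad B=\{\xi\in\R^n:|\xi|\leq K_0\}.$$
We have $N\geq2n+1$. By Whitney's theorem \cite{Hir76}, there is a smooth $R:B\to\R^N$ with $|R|\leq\theta$ and $\|dR\|\leq\theta$ such that $\Psi=Q_1+R$ is an embedding of $B$. Take $A,k,r$ from Lemma \ref{normal}. All these choices precede the choice of $\lambda$, and $K$ will again denote constants independent of $\lambda$.

For large $\lambda$, take $D,Z$ from Proposition \ref{model} and define
$$\eta=\theta/\lambda,\qquad F=\Psi(D)+\eta A(D)Z .$$
Then
\begin{equation}\label{Fdot}
\dot F=(Q_1\circ D)^{\textstyle\cdot}+dR(D)\dot D+\eta\,\big(dA(D)\dot D\big)Z+\eta A(D)\dot Z .
\end{equation}
By assertions (1) and (2) of the proposition,
$$\|F-F_0\|_1\leq C\epsilon+3\theta K_0+K/\lambda\leq(C+4)\epsilon$$
for large $\lambda$. Also $\eta|Z|\leq r$ for large $\lambda$, so Lemma \ref{normal} gives
\begin{equation}\label{read}
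|\Delta D|\leq K|\Delta F|,\qquad\eta|\Delta Z|\leq2|\Delta F| .
\end{equation}
If $F(x)=F(y)$, then $D(x)=D(y)$, and hence $|\Delta H|\leq2C\epsilon<1$. Thus $F$ satisfies $(i)$.

We estimate the increments of the four terms of \eqref{Fdot}, using assertions (2)--(5) of the proposition and \eqref{read}. Up to errors of at most $Ke^{-\lambda}$, they are bounded respectively by
\begin{align*}
K|\Delta D|&\leq K|\Delta F|,\\
\theta C|\Delta Z|+K|\Delta D|&\leq(2C\lambda+K)|\Delta F|,\\
\eta K(|\Delta D|+|\Delta Z|)&\leq K|\Delta F|,\\
\eta(C\lambda+K)|\Delta Z|+\eta K\lambda|\Delta D|&\leq(2C\lambda+K)|\Delta F| .
\end{align*}
Therefore
$$|\Delta\dot F|\leq(4C\lambda+K)|\Delta F|+Ke^{-\lambda}.$$
For large $\lambda$, this gives $(ii)$ with $\mu=\lambda/2$ and $C_*=10C$. Since $\epsilon$ can be arbitrarily small, $E(j;C_*)$ is dense.

We prove (2). By Baire's theorem, $E=\bigcap_jE(j;C_*)$ is a dense $G_\delta$-set. Each $F\in E$ is injective, and hence an embedding. Let $\mu_j\geq j$ be numbers as in $(ii)$, and put
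$$\omega(r)=\inf_j\,(C_*\mu_jr+e^{-\mu_j}).$$
This function is concave and nondecreasing, vanishes at $0$, is continuous, and satisfies $\omega(r)\geq C_*r$. Clearly $|\Delta\dot F|\leq\omega(|\Delta F|)$. For every $\delta>0$ and every $j$,
$$\int_0^\delta\frac{dr}{\omega(r)}\geq\frac{\log(1+C_*\mu_j\delta e^{\mu_j})}{C_*\mu_j}.$$
The right side tends to $1/C_*$ as $j\to\infty$. So the integral over $(0,\delta)$ is at least $1/C_*$ for every $\delta>0$, which forces it to diverge. Thus $\omega$ is an Osgood modulus.

We prove (3). Following McShane \cite{McS34}, define
$$v_i(z)=\inf_{x\in X}\big(\dot F_i(x)+\omega(|z-F(x)|)\big)\qquad(1\leq i\leq N).$$
Since $\omega$ is subadditive, $v_i$ has modulus $\omega$. By (2), $v_i\circ F=\dot F_i$. Truncating each $v_i$ at $\pm\sup|\dot F|$, we obtain a bounded field $V$ with modulus $\sqrt N\,\omega$ and $V\circ F=\dot F$. Hence $t\mapsto F(\varphi_tx)$ is the unique solution of $\dot z=V(z)$ starting at $F(x)$.
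\end{proof}

Compact subsets of $\R^N$ are finite-dimensional, so we have the following characterization.

\begin{cor}
A flow on a compact metric space $X$ is reconstructed by an ordinary differential equation with unique solutions if and only if $\dim X<\infty$.
\end{cor}

Remark 1. In Theorem \ref{main}, Osgood fields cannot be replaced by Lipschitz fields. A Lipschitz map on a compact subset of $\R^N$ has finite topological entropy \cite[Section 3.2]{KH95}. On the other hand, the suspension of a Cantor set homeomorphism of infinite entropy is a flow of infinite entropy on a one-dimensional space.

\section{Application: Global attractors of dissipative equations}

Let $(S(t))_{t\geq0}$ be a continuous semiflow on a real Hilbert space. A {\it global attractor} is a compact set $\cA$ that attracts bounded sets and satisfies $S(t)\cA=\cA$. If every $S(t)$ is injective on $\cA$, the semiflow extends to a flow $\varphi$ on $\cA$, and Theorem \ref{main} answers Problem \ref{problem}.

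The reconstructing equation can also be made dissipative by the method of \cite{PRS11}. We use two facts from that paper, which rest on shape theory and cellularity.\\
$(A)$ A global attractor has the shape of a point.\\
$(B)$ If a compact set $Y\subset\R^N$, $N\geq5$, has the shape of a point, then there is a proper $C^2$ function $h:\R^{N+1}\to[0,\infty)$ that vanishes exactly on $Y\times\{0\}$ and has no critical points outside this set.

\begin{thm}\label{attractor}
Let $\cA$ be the global attractor of a continuous semiflow on a real Hilbert space. Suppose that $\dim\cA\leq d$ and that the semiflow is injective on $\cA$. Let $N\geq163(d+1)$, $F_0\in C^1_\varphi(\cA,\R^N)$ and $\epsilon>0$. Then there are an embedding $F:\cA\to\R^N\subset\R^{N+1}$ with $\|F-F_0\|_1<\epsilon$ and an Osgood field $V'$ on $\R^{N+1}$ such that\\
$(1)$ the equation $\dot z=V'(z)$ reconstructs $(\cA,\varphi)$ through $F$, and\\
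$(2)$ this equation has a global attractor, which contains $F(\cA)$ and lies in the $\epsilon$-neighborhood of $F(\cA)$.
\end{thm}

\begin{proof}
Take $F$ and $V$ from Theorem \ref{main}, with $\|F-F_0\|_1<\epsilon$. Extend $V$ to $\R^{N+1}$ by $(z,s)\mapsto(V(z),0)$. By $(A)$ and $(B)$, there is a function $h$ as above for $Y=F(\cA)$. Choose $\delta>0$ so that $\{h\leq\delta\}$ lies in the $\epsilon$-neighborhood of $Y$.

Let $\psi$ be a smooth function equal to $1$ near $Y$ and supported in $\{h<\delta/2\}$. Let $u$ be a smooth positive function decaying so fast that $u\nabla h$ is bounded and Lipschitz. Put
$$V'=\psi V-u\nabla h .$$
This is an Osgood field, because a concave modulus dominates a multiple of $r$ near $0$. It agrees with $V$ on $Y$, which proves (1).

On $\{h\geq\delta/2\}$, the derivative of $h$ along solutions is $-u|\nabla h|^2<0$. Since $h$ is proper, the compact set $\{h\leq\delta\}$ is positively invariant and absorbs bounded sets. It therefore contains a global attractor, and this attractor contains the compact invariant set $Y$.
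\end{proof}

The two-dimensional Navier--Stokes equations, with time-independent $L^2$ forcing on a smooth bounded domain or on the torus, have a global attractor of finite fractal dimension and satisfy backward uniqueness \cite{Tem97}. So Theorem \ref{attractor} applies to them at every Reynolds number. As $F_0$ one may take the first $N$ coefficients of the velocity in the eigenfunctions of the Stokes operator. The resulting equation reproduces every orbit on the attractor, with its time parametrization, in coordinates as close as we wish to these coefficients.

Remark 2. If the semiflow is not injective on $\cA$, Theorem \ref{main} applies to the flow on the inverse limit of $(\cA,S(1))$, whose dimension is at most $\dim\cA$. The semiflow on $\cA$ is then a factor of a compact invariant set of an Osgood field.

Remark 3. We do not obtain a linear embedding, and the constant $163$ is not optimized. As in Theorem \ref{prs}, we do not show that $F(\cA)$ is itself the global attractor of the finite-dimensional equation. We also do not know whether the field can be chosen Lipschitz whenever the flow has finite entropy.

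\end{document}
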